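\documentclass[a4paper,UKenglish,cleveref,autoref]{lipics-v2021}
\usepackage{amsmath,amssymb,mathtools}
\hideLIPIcs
\nolinenumbers
\title{Finite-Domain and Finite-on-Top-of-Temporal CSPs in Rank Logic}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\titlerunning{Finite and Finite-on-Top-of-Temporal CSPs in Rank Logic}
\authorrunning{Claude}
\newcommand{\FPC}{\mathrm{FPC}}
\newcommand{\FPR}{\mathrm{FPR}}
\newcommand{\A}{\mathfrak A}
\newcommand{\B}{\mathfrak B}
\newcommand{\D}{\mathfrak D}
\newcommand{\X}{\mathfrak X}
\newcommand{\Zs}{\mathfrak Z}
\newcommand{\Pf}{\mathfrak P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\mi}{\mathrm{mi}}
\newcommand{\mx}{\mathrm{mx}}
\newcommand{\tll}{\mathrm{ll}}
\newcommand{\ppop}{\mathrm{pp}}
\newcommand{\lex}{\mathrm{lex}}
\DeclareMathOperator{\Pol}{Pol}
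\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\CSP}{CSP}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Max}{Max}

\begin{document}
\maketitle

\begin{abstract}
We show that rank logic, the extension of fixed-point logic with counting by matrix rank over prime fields, defines every tractable finite-domain constraint satisfaction problem (CSP), and we determine which fields are needed. The classification extends to finite-on-top-of-temporal templates, that is, to first-order expansions of finitely many disjoint copies of $(\Q;<)$.

For a set $P$ of primes, such a CSP is definable with rank operators over the fields $\F_p$, $p\in P$, if and only if the template avoids three kinds of pp-constructions: $K_3$, linear equations modulo a prime outside $P$, and, if $2\notin P$, the temporal relation $X$. The case $P=\emptyset$ is the classification of Bodirsky and Grzywaczyk. As an application, rank logic captures polynomial time on structures of bounded colour class size.

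The algorithm nests singleton tests to bounded depth around linear systems over prime fields. Its analysis passes to a product instance that has many solutions, and there reduces the affine case to a Nullstellensatz degree bound for nilpotent algebras. The lower bound for $X$ is a Fourier argument on rigid linear systems.
\end{abstract}

\section{Introduction}\label{sec:introduction}
The constraint satisfaction problem $\CSP(\B)$ of a relational structure $\B$, the \emph{template}, asks whether a given finite structure has a homomorphism to $\B$. For finite $\B$ the problem is in P or NP-complete~\cite{Bulatov,Zhuk}. The algorithms of Bulatov and Zhuk make arbitrary choices along the way. Descriptive complexity asks whether the tractable cases can also be defined in a natural logic, which has no access to such choices.

For fixed-point logic with counting ($\FPC$) the answer is negative, and the reason is known exactly: a finite-domain CSP is in $\FPC$ if and only if it cannot simulate linear equations modulo any prime~\cite{ABD,BartoKozik}. \emph{Rank logic} ($\FPR$) was introduced to supply the missing linear algebra~\cite{DGHL}. It has an operator for the rank of a definable matrix over $\F_p$, for each prime $p$. We write $\FPR_P$ for the fragment that uses only primes from a set $P$, so that $\FPR_\emptyset=\FPC$.

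Rank logic does not capture P on all finite structures~\cite{GP,Lichter}. The separating problems, however, use unboundedly many primes, or the rings $\Z_{2^i}$ for unbounded $i$. They leave open whether $\FPR$ defines every tractable CSP with a fixed template. This is not clear even for the templates that are closest to linear algebra.

\begin{example}
Let $G$ be a finite group, and let $\B$ have domain $G$ and finitely many cosets of subgroups of powers of $G$ as relations. Then $\CSP(\B)$ is in P. For $G=\Z_q$ this is the solvability of linear equations modulo $q$; the definability of such problems in rank logic was raised in~\cite{DGHKP}. For the dihedral group of order eight, the singleton version of the combined linear and integer programming relaxation fails~\cite{ZhukSingleton}.
\end{example}

\begin{example}
Let $\X=(\Q;X)$, where $X$ consists of the triples whose minimum occurs exactly twice. Then $\CSP(\X)$ is in $\FPR_{\{2\}}$ but not in $\FPC$, although $\X$ does not pp-construct linear equations~\cite{BR}.
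\end{example}

\subsection{Finite on Top of Temporal}
Bodirsky and Grzywaczyk~\cite{BG} introduced a class that accommodates both examples. Let $\D_k$ have domain $[k]\times\Q$, the usual order $<_i$ on each part $C_i=\{i\}\times\Q$, and the equivalence relation $\sim$ whose classes are the parts. A structure is \emph{finite-on-top-of-temporal} if it is a first-order expansion of some $\D_k$ with finite signature. The \emph{colour} of $(i,a)$ is $\pi(i,a)=i$. They determined which of these CSPs are in $\FPC$, and asked which are in P.

\subsection{The Classification}
Let $\Zs_p$ be the structure on $\Z_p$ with the relation $x+y=z+t$ and all singleton relations.

\begin{theorem}\label{thm:main}
Let $P$ be a set of primes, and let $\B$ be finite or finite-on-top-of-temporal. The following are equivalent.
\begin{enumerate}
\item $\CSP(\B)$ is definable in $\FPR_P$.
\item $\B$ does not pp-construct $K_3$, does not pp-construct $\Zs_p$ for any prime $p\notin P$, and, if $2\notin P$, does not pp-construct $\X$.
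\end{enumerate}
\end{theorem}

Taking all primes, we find that rank logic defines all the tractable problems. This also answers the question from~\cite{BG} just mentioned.

\begin{corollary}\label{cor:dichotomy}
Let $\B$ be finite or finite-on-top-of-temporal. If $\B$ does not pp-construct $K_3$, then $\CSP(\B)$ is definable in $\FPR$, and hence is in P. Otherwise, $\CSP(\B)$ is NP-complete and not definable in $\FPR$.
\end{corollary}

The proof goes through a condition on polymorphisms. A finite structure and its core, expanded by all singleton relations, pp-construct each other~\cite{BOP}. So we assume from now on that a finite template has domain $[k]$ and contains all singleton relations, and we let $\pi$ be the identity for it. In both cases, every polymorphism $f$ induces an idempotent operation $\widetilde f$ on the colour set $[k]$.

Let $\mathcal T_P$ consist of the temporal operations $\min$, $\mi$, $\tll$ and their duals, together with $\mx$ and its dual if $2\in P$ (see Section~\ref{sec:temporalprelim}).

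\begin{theorem}\label{thm:algebraic}
The items of Theorem~\ref{thm:main} are equivalent to the conjunction of the following two conditions.
\begin{enumerate}[(a)]
\item If $\B$ is infinite, then for each $i\in[k]$ the local closure $\mathcal C_i$ of $\{f|_{C_i}\mid f\in\Pol(\B)\}$ contains an operation from $\mathcal T_P$.
\item For some $g\in\Pol(\B)$, the operation $\widetilde g$ is a weak near-unanimity operation whose arity is at least $3$ and is divisible by every prime $p\le k$ outside $P$.
\end{enumerate}
\end{theorem}

The finite case has a consequence beyond constraint satisfaction. A structure has \emph{colour class size at most $c$} if one of its relations is a total preorder whose classes have at most $c$ elements. Rank logic was known to capture P on certain classes of this kind, including the case $c=2$; see~\cite{AGGP,GP}.

\begin{theorem}\label{thm:capture}
For every $c$ and every finite relational signature, $\FPR$ defines a canonisation of the structures of colour class size at most $c$. Hence $\FPR$ captures polynomial time on these structures.
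\end{theorem}

\subsection{Algorithm and Proof Idea}
The algorithm keeps a list of permitted assignments for every small set of variables. Its basic test asks whether the lists have a Nullstellensatz design of bounded degree over each of finitely many prime fields. Around this test it nests singleton tests to a depth that depends only on the template.

Each level of nesting is spent on one reduction, which shrinks the colour lists of many variables at once. Take the product $R$ of the certificates of all singleton tests, and form a new instance whose variables are the pairs $(x,w)$ with $w$ in the $R$-list of $x$. This instance has many genuine solutions, one for each factor of $R$ to begin with. Any solution maps $R$ to a consistent system for the original instance. We look for a solution that avoids part of a list, uniformly in $w$.

If the list has a strong subuniverse in Zhuk's sense, then conditions on pairs of coordinates suffice. If it has an affine quotient, then the genuine solutions serve as constants for a polynomial retraction onto a nilpotent algebra of prime power order. In such an algebra we can round a design over the prime field. When a single colour per variable is left, the temporal part is solved greedily.

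\subsection{Related Work}
The idea of multiplying singleton certificates and fixing colours by one operation on the product is due to Bodirsky and Grzywaczyk~\cite{BG}, who apply a polymorphism term in the bounded width case. In the affine case we use a solution of the product instance that need not be a term. Section~\ref{sec:temporal} follows their use of normal forms from~\cite{Products}. Sampling comes from~\cite{BMT}, and singleton algorithms for temporal CSPs from~\cite{Mottet,ZhukSingleton}.

Barto, Hadek, and Zhuk~\cite{BHZ} showed that higher levels of the $\Z_p$-relaxation solve equations modulo $p^2$ and, for $p=2$, the dihedral example above. Lemma~\ref{lem:rounding} treats all nilpotent Mal'tsev algebras of prime power order. Relaxations over the integers, such as cohomological consistency~\cite{OC}, use a stronger primitive than rank logic: the techniques of~\cite{OC} distinguish the structures of~\cite{Lichter}. Lichter and Pago~\cite{LP} showed that several other integer relaxations fail on tractable templates. We use Zhuk's strong subalgebras~\cite{ZhukStrong} and tame congruence theory~\cite{HM}, but not the dichotomy theorem itself.

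\section{Preliminaries}\label{sec:preliminaries}
\subsection{Rank Logic}
We use the definitions of~\cite{GP}. Formulas are evaluated in the input structure together with a number sort, and number variables are bounded by closed numeric terms. A numeric term with two tuples of variables defines a matrix. For $p\in P$, the logic $\FPR_P$ has a term for the rank of this matrix over $\F_p$, in addition to counting terms and inflationary fixed points. In particular, it can test whether a definable linear system over $\F_p$ is solvable.

\subsection{Structures and CSPs}
For polymorphisms, primitive positive (pp-) definitions and pp-constructions we refer to~\cite{Book}. Our templates are $\omega$-categorical, so a non-empty relation is pp-definable if and only if all polymorphisms preserve it. The structure $K_3$ pp-constructs every finite structure.

A pp-construction yields a Datalog reduction between the CSPs (\cite{ABD}, \cite[Theorem~2.7]{BR}), and $\FPR_P$ is closed under such reductions. So if $\B$ pp-constructs $\B'$ and $\CSP(\B)$ is in $\FPR_P$, then $\CSP(\B')$ is in $\FPR_P$.

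The word \emph{orbit} refers to the group $\Aut(\D_k)=\Aut(\Q;<)^k$ for infinite templates, and to the trivial group for finite ones. An orbit of tuples is given by the colours of the entries and the weak order within each colour. An operation $f$ is \emph{canonical} if the orbit of $f(a^1,\dots,a^m)$ depends only on the orbits of the tuples $a^1,\dots,a^m$. By the product Ramsey theorem, for every $f\in\Pol(\B)$ there is a canonical $g\in\Pol(\B)$ with $\widetilde g=\widetilde f$ (see~\cite{BPT,Book}).

\subsection{Algebras}\label{sec:algebras}
An operation $w$ is a \emph{weak near-unanimity operation} (WNU) if $w(y,x,\dots,x)=w(x,y,x,\dots,x)=\dots=w(x,\dots,x,y)$. A \emph{Mal'tsev} operation satisfies $d(x,y,y)=d(y,y,x)=x$. A \emph{polynomial} of an algebra is a term operation with some arguments fixed to constants. An idempotent algebra is \emph{$p$-affine} if, up to isomorphism, its domain is $\Z_p^s$ with $s\geq1$, it preserves $x_1+x_2=x_3+x_4$, and $x-y+z$ is a term operation.

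Following~\cite{ZhukStrong}, a subuniverse $S$ of a finite idempotent algebra $M$ can have the following \emph{types}.
\begin{itemize}
\item It has type $\mathrm{BA}(t)$, for a binary term $t$, if $t(S,M)\cup t(M,S)\subseteq S$.
\item It is \emph{central} if it is absorbing and no $a\in M\setminus S$ has $(a,a)$ in the subuniverse generated by $(\{a\}\times S)\cup(S\times\{a\})$.
\item It has type $\mathrm{PC}$ if it is $M$, is empty, or is a block of a congruence whose quotient is a product of polynomially complete algebras without nontrivial binary absorbing, central or projective subuniverses.
\end{itemize}
Here \emph{nontrivial} means non-empty and proper. The set $M$ itself has every type. We need only the following facts.

\begin{theorem}[{\cite[Theorems 3.3 and 3.5, Lemmas 3.4, 4.1 and 4.5]{ZhukStrong}}]\label{thm:zhuk}
Let all algebras be finite and idempotent.
\begin{enumerate}[(i)]
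\item An algebra with at least two elements and a WNU term operation has a nontrivial subuniverse of one of the three types, or a $p$-affine quotient.
\item Let $H\le M_1\times\dots\times M_n$ be subdirect, $n\ge2$, and let $S_i\le M_i$ all have the same type $T$. The first projection of $H\cap\prod_iS_i$ has type $T$ in $M_1$, provided that $T\ne\mathrm{PC}$ or $M_1$ has no nontrivial central subuniverse.
\item In the situation of \textup{(ii)}, if $n\geq 3$ and any $n-1$ of the conditions $x_i\in S_i$ can be met simultaneously in $H$, then all $n$ can.
\item A WNU term operation of a $p$-affine algebra has the form $t\cdot(x_1+\dots+x_n)$ with an integer $t$.
\item If an algebra has no WNU term operation of arity $n\ge3$, then some quotient of a subalgebra is essentially unary with at least two elements, or is $p$-affine with $p\mid n$.
\end{enumerate}
\end{theorem}

An algebra $(N;d)$ is \emph{$p$-triangular} if $d$ is Mal'tsev and $N$ can be identified with $\F_p^h$ so that the coordinates of $d$ have the form
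\[
d(x,y,z)^i=x^i-y^i+z^i+f_i(x^{<i},y^{<i},z^{<i})
\]
for some functions $f_i$. These are the finite nilpotent Mal'tsev algebras whose order is a power of $p$~\cite[Chapter~7]{FM}. The class is closed under finite products and homomorphic images. A finite algebra is \emph{E-minimal} if each idempotent unary polynomial is constant or the identity.

\begin{theorem}[{\cite[Theorems 4.32 and 13.9]{HM}}]\label{thm:hm}
Let $N$ be a finite E-minimal algebra with a Mal'tsev polynomial $d$ and a quotient that is polynomially equivalent to $(\Z_p;+)$. Then $(N;d)$ is $p$-triangular.
\end{theorem}

In the terminology of~\cite{HM}, the quotient forces $N$ to have type $\mathbf 2$, and Theorem~13.9 there gives the triangular form.

\subsection{Temporal CSPs}\label{sec:temporalprelim}
Take increasing maps $\alpha,\beta,\gamma\colon\Q\to\Q$ with $\alpha(x)<\beta(x)<\gamma(x)<\alpha(y)$ whenever $x<y$. We use the following binary operations, besides $\min$.
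\begin{itemize}
\item $\mi(x,y)$ is $\alpha(x)$ if $x=y$, is $\beta(y)$ if $x>y$, and is $\gamma(x)$ if $x<y$.
\item $\mx(x,y)$ is $\alpha(\min(x,y))$ if $x\neq y$, and is $\beta(x)$ if $x=y$.
\item $\lex$ orders pairs $(x,y)$ by $x$ and then by $y$.
\item $\ppop$ puts the pairs with $x\le0$ first, compared by $x$ only, followed by the other pairs, compared by $y$ only.
\item $\tll$ refines $\ppop$ by breaking all ties with the remaining coordinate.
\end{itemize}
The \emph{dual} of an operation is its conjugate by $x\mapsto-x$.

\begin{theorem}[\cite{BK,Book,BR}]\label{thm:temporal}
\begin{enumerate}[(i)]
\item A finite-signature first-order expansion of $(\Q;<)$ that does not pp-construct $K_3$ is preserved by $\min$, $\mi$, $\mx$, $\tll$ or one of their duals. If it does not pp-construct $\X$ either, then it is preserved by $\min$, $\mi$, $\tll$ or one of their duals.
\item Consider a locally closed clone that contains $\Aut(\Q;<)$. If it contains $\min$, $\mi$ or $\mx$, it contains $\ppop$. If it contains $\tll$, it contains $\lex$. If it contains $\ppop$ and $\lex$, it contains $\tll$.
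\end{enumerate}
\end{theorem}

\section{Nested Consistency with Designs}\label{sec:systems}
Up to the end of Section~\ref{sec:implementation}, let $\B$ satisfy the conditions of Theorem~\ref{thm:algebraic}, and let $\A$ be an instance with a non-empty set of variables $A$. Fix $r\geq3$ that bounds the arities in $\B$, and put $P_0=\{p\in P\mid p\le\max(k,2)\}$. We also use a constant $\ell\ge r$. It depends only on $\B$ and is chosen in Section~\ref{sec:affine}.

\subsection{Systems and Designs}
A \emph{system} $L$ assigns to each non-empty $U\subseteq A$ with $|U|\le r$ a finite non-empty set $L_U$ of maps with domain $U$. We require that, for $U'\subseteq U$, the restrictions of the maps in $L_U$ form exactly $L_{U'}$. We write $L_x$ for the set of values at $x$. We call $L$ a \emph{system for $\A$} if the values lie in $B$ and each $u\in L_U$ satisfies all constraints whose variables lie in $U$. A map on an arbitrary subset of $A$ is \emph{valid} if all its restrictions to at most $r$ variables belong to $L$.

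Put $\Omega=\prod_{x\in A}L_x$, and fix a prime $p$. We define two spaces of functions $\Omega\to\F_p$.
\begin{itemize}
\item $\cF_t$ is spanned by the functions that depend on at most $t$ variables.
\item $\cI_t$ is spanned by the functions that, for some $U$ with $|U|\le t$, depend only on $U$ and vanish whenever the restriction to $U$ is valid.
\end{itemize}
Then $\cI_t\subseteq\cF_t$, $\cF_s\cF_t\subseteq\cF_{s+t}$ and $\cI_s\cF_t\subseteq\cI_{s+t}$. A \emph{$p$-design} of $L$ is a linear map $E\colon\cF_\ell\to\F_p$ with $E(1)=1$ that vanishes on $\cI_\ell$. A design of a subsystem gives one of $L$, by restricting functions.

\begin{definition}
A system $L$ is \emph{$0$-consistent} if it has a $p$-design for every $p\in P_0$. It is \emph{$(j+1)$-consistent} if it is $0$-consistent and, for all $U$ and $u\in L_U$, there is a $j$-consistent subsystem $K^{U,u}$ with $K^{U,u}_U=\{u\}$. We call $K^{U,u}$ a \emph{certificate}.
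\end{definition}

The \emph{product} of two systems has the lists $L_U\times L'_U$, read as sets of maps into pairs. For a family $\sigma$ of maps $\sigma_x$ defined on $L_x$, the \emph{image} $\sigma(L)$ is obtained by applying $\sigma$ to all lists coordinatewise.

\begin{lemma}\label{lem:closure}
Products, images, and restrictions to a subset of the variables preserve $j$-consistency.
\end{lemma}
\begin{proof}
For an image, $f\mapsto E(f\circ\sigma)$ is a design, because $\sigma$ sends valid maps to valid maps. Restrictions are treated in the same way.

For a product, $\cF_\ell(L\times L')$ is contained in $\cF_\ell(L)\otimes\cF_\ell(L')$, so $E\otimes E'$ is defined on it. The space $\cI_\ell(L\times L')$ is spanned by the indicator functions of pairs of maps on a common set of at most $\ell$ variables, one of which is invalid. These are annihilated by $E\otimes E'$.

This proves the case $j=0$. For the induction step, use products of certificates, the image of the certificate of a preimage, and restrictions of certificates, respectively.
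\end{proof}

\subsection{The Algorithm}\label{sec:algorithm}
Let the \emph{sample} be $B$ if $\B$ is finite, and $[k]\times\{1,\dots,|A|\}$ otherwise. The algorithm accepts if there is a $(2^k+1)$-consistent system for $\A$ with values in the sample. We show in Section~\ref{sec:implementation} how to test this.

If $\A$ has a solution, then it has one with values in the sample. Its restrictions form a system that is $j$-consistent for all $j$, so the algorithm accepts. The next two sections prove the converse.

\section{Determining the Colours}\label{sec:colours}
Let $g$ be as in condition~(b), and assume that it is canonical. All algebras in this section, except the triangular ones, have the single basic operation induced by $g$. For a system $L$ for $\A$, let $M_x(L)$ be the subuniverse of $([k];\widetilde g)$ generated by the colours in $L_x$. The main work is the following step.

\begin{lemma}\label{lem:step}
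Let $L$ be a $(j+1)$-consistent system for $\A$, and let $M$ be one of the sets $M_x(L)$, with $|M|\ge2$. Then there is a $j$-consistent system $L'$ for $\A$ such that $M_x(L')\subseteq M_x(L)$ for all $x$, and $M_x(L')\ne M$ whenever $M_x(L)=M$.
\end{lemma}

Fix $L$ and $M$, and write $M_x=M_x(L)$. For $x\neq y$, let $M_{xy}\le M_x\times M_y$ be generated by the colour pairs of $L_{\{x,y\}}$. It is subdirect.

\subsection{The Product of All Certificates}
Let $R$ be the product of certificates $K^{U,u}$, one for each $U$ and each $u\in L_U$. It is $j$-consistent by Lemma~\ref{lem:closure}. Put
\[
A'=\{(x,w)\mid x\in A,\ w\in R_x\}.
\]
Each factor of $R$ gives a map $A'\to B$, which sends $(x,w)$ to the corresponding entry of $w$. We call these maps \emph{letters}.

Let $Y$ range over the non-empty subsets of $A'$ of size at most $r$. Since $g$ is canonical, the orbits of maps $Y\to B$ form a finite algebra $T_Y$, and restrictions are homomorphisms. A letter determines an element of $\prod_YT_Y$. Let $\Sigma$ be the subalgebra generated by the letters, and let $\Sigma_Y$ be its projection to $T_Y$. For $Y=\{c\}$ we write $\Sigma_c$, and we identify orbits of single elements with colours.

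Let $\overline Y\subseteq A$ be the set of first components of $Y$. For $u\in L_{\overline Y}$, let $u^Y$ be the map $(x,w)\mapsto u(x)$ on $Y$. We call $Y$ \emph{listed} if $Y=\{(x,w(x))\mid x\in U\}$ for some $U$ and some $w\in R_U$.

\begin{lemma}\label{lem:product}
\begin{enumerate}[(i)]
\item For every $Y$ and every $u\in L_{\overline Y}$, the orbit of $u^Y$ lies in $\Sigma_Y$.
\item If $Y$ is listed, then these orbits generate $\Sigma_Y$. In particular, $\Sigma_{(x,w)}=M_x$.
\item Every family $(o_Y)\in\prod_Y\Sigma_Y$ that is compatible with restrictions is realised by a map $\sigma\colon A'\to B$. The image $\sigma(R)$ is a $j$-consistent system for $\A$, and $M_x(\sigma(R))\subseteq M_x$ for all $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
The letter that belongs to $K^{\overline Y,u}$ agrees with $u^Y$ on $Y$, whatever the second components in $Y$ are. This gives~(i). On a listed $Y$, every letter has the form $u^Y$ with $u\in L_{\overline Y}$, which gives~(ii).

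For~(iii), the finite case is clear. In the infinite case, the family specifies a colour for each element of $A'$ and a comparison for each pair of equal colour. Since $r\ge3$, the comparisons form a weak order on each colour, so they are realised in $B$.

By~(ii), and because $g$ is a polymorphism, $\sigma$ satisfies the constraints of $\A$ on every listed set, and $\sigma(x,w)$ has its colour in $M_x$. Lemma~\ref{lem:closure} gives $j$-consistency.
\end{proof}

It remains to find a compatible family whose colours at $(x,w)$, for each $x$ with $M_x=M$, lie in a proper subuniverse that does not depend on $w$. We distinguish the cases of Theorem~\ref{thm:zhuk}(i).

\subsection{Strong Subuniverses}
Suppose that $M$ has a nontrivial subuniverse of type $T$. We choose $T=\mathrm{PC}$ only if $M$ has no nontrivial central subuniverse. Call a family of non-empty subuniverses $S_x\le M_x$ of type $T$ \emph{coherent} if $M_{xy}$ meets $S_x\times S_y$ for all $x\ne y$.

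\begin{lemma}\label{lem:coherent}
For a coherent family, there is $\sigma\in\Sigma$ with $\sigma_{(x,w)}\in S_x$ for all $(x,w)\in A'$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:product}(i), the projection of $\Sigma$ to two coordinates $(x,w)$ and $(y,w')$ contains $M_{xy}$ if $x\ne y$, and contains the diagonal of $M_x$ if $x=y$. So any one or two of the conditions can be met. A minimal set of conditions that cannot be met would therefore have at least three members. The projection of $\Sigma$ to these coordinates is subdirect, so this contradicts Theorem~\ref{thm:zhuk}(iii).
\end{proof}

The family $S_x=M_x$ is coherent. Suppose that a coherent family has $S_y=M_y=M$. Let
\[
S=\{b\in M\mid\text{for every $x\ne y$ there is $a\in S_x$ with $(a,b)\in M_{xy}$}\}.
\]
By Theorem~\ref{thm:zhuk}(ii), each $x$ contributes a subuniverse of type $T$. The same statement for the diagonal relation shows that their intersection $S$ has type $T$.

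The set $S$ is non-empty. Indeed, take $\sigma$ from Lemma~\ref{lem:coherent} and any $w\in R_y$. For each $x\neq y$ there is $w'\in R_x$ such that $\{(x,w'),(y,w)\}$ is listed. Then $(\sigma_{(x,w')},\sigma_{(y,w)})\in M_{xy}$ by Lemma~\ref{lem:product}(ii), and so $\sigma_{(y,w)}\in S$.

If $S\ne M$, replace $S_y$ by $S$. Otherwise, replace $S_y$ by any nontrivial subuniverse of type $T$. In both cases the family remains coherent. Repeating this, we reach a coherent family with $S_x\neq M$ whenever $M_x=M$. Lemmas~\ref{lem:coherent} and~\ref{lem:product}(iii) now prove Lemma~\ref{lem:step} in this case.

\subsection{Rounding in Triangular Algebras}
For the affine case we need a degree bound. Its first ingredient is the familiar reason why nilpotent algebras of prime power order have few term operations (compare~\cite{BermanBlok}).

\begin{lemma}\label{lem:degree}
For all $p$ and $h$ there is $D$ with the following property. If $N=\F_p^h$ is $p$-triangular, $t$ is a term operation of any arity, and $f\colon N\to\F_p$, then $f\circ t$ is a sum of functions that each depend on at most $D$ arguments.
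\end{lemma}
\begin{proof}
Put $D_1=1$ and $D_i=3(p-1)(D_1+\dots+D_{i-1})$. Every function on a power of $\F_p$ is a polynomial with exponents at most $p-1$. By induction on $t$, the $i$-th coordinate of $t$ is therefore a sum of functions of at most $D_i$ arguments. Take $D=(p-1)(D_1+\dots+D_h)$.
\end{proof}

\begin{lemma}\label{lem:chain}
Let $H$ be a non-empty subuniverse of a $p$-triangular algebra $\F_p^h$. There are subuniverses $\F_p^h=H^0\supseteq\dots\supseteq H^h=H$ such that each $H^{i+1}$ is the zero set of a homomorphism $(H^i;d)\to(\F_p;x-y+z)$.
\end{lemma}
\begin{proof}
Let $H^i$ consist of the elements that agree with some element of $H$ in the first $i$ coordinates.

Suppose that some $a,a'\in H$ first differ in coordinate $i+1$. The Mal'tsev identities give $f_{i+1}(x,x,z)=0$. So $c\mapsto d(a,a',c)$ fixes the first $i$ coordinates and adds a non-zero constant to the next. Hence $H^{i+1}=H^i$, and we take the zero map.

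Otherwise, coordinate $i+1$ on $H$ is a function $q$ of the first $i$ coordinates. Closure of $H$ under $d$ says that
\[
q(d(x,y,z)^{\le i})=q(x^{\le i})-q(y^{\le i})+q(z^{\le i})+f_{i+1}(x^{\le i},y^{\le i},z^{\le i})
\]
on $H^i$. Thus $x\mapsto x^{i+1}-q(x^{\le i})$ is the required homomorphism.
\end{proof}

For maps $y,y'$ from $\Omega$ to a finite set, write $y\equiv_t y'$ if, for every $\F_p$-valued function $f$ on that set, $f\circ y$ and $f\circ y'$ lie in $\cF_t$ and their difference lies in $\cI_t$. We use two rules.
\begin{enumerate}[(R1)]
\item If $y_i\equiv_t y_i'$ for $i\le m$, then $(y_1,\dots,y_m)\equiv_{mt}(y_1',\dots,y'_m)$. To see this, expand $f$ into products of unary functions and replace one factor at a time.
\item If $a\in\cI_t$, then $a\equiv_{(p-1)t}0$, because $f(a)-f(0)$ is a polynomial in $a$ of degree less than $p$ without constant term.
\end{enumerate}

\begin{lemma}\label{lem:rounding}
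For all $p$, $r$ and $n_0$ there is $t$ such that the following holds. Consider finitely many $p$-triangular algebras $N_c$ with at most $n_0$ elements each. Consider also constraints $e=(c,c',H_e)$ with $H_e\le N_c\times N_{c'}$, whose set of solutions $\Sol\subseteq\prod_cN_c$ is non-empty. Let $y_c\colon\Omega\to N_c$ depend on at most $r$ variables each. Suppose that for every constraint $e$ there is a set $U$ of at most $r$ variables such that $y_c$ and $y_{c'}$ depend only on $U$, and $(y_c(u),y_{c'}(u))\in H_e$ whenever $u|_U$ is valid.

Then there is a map $z\colon\Omega\to\Sol$ with $z_c\equiv_t y_c$ for all $c$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:chain} to each $H_e$, and pad the chains to a common length $h\le2\log_2n_0$. Let $\Sol^i$ be the set of solutions when every $H_e$ is replaced by $H_e^i$. Let $D\geq1$ be a bound from Lemma~\ref{lem:degree} for all $N_c$. We construct maps $z^i\colon\Omega\to\Sol^i$ with $z^i_c\equiv_{t_i}y_c$, where $t_0=r$ and $t_{i+1}=2(p-1)Dt_i$. Start with $z^0=y$.

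Given $z^i$, let $s_e\colon H_e^i\to\F_p$ be the homomorphism with zero set $H_e^{i+1}$. Together these form a homomorphism $s$ from $\Sol^i$ to a power of $(\F_p;x-y+z)$, with zero set $\Sol^{i+1}$. Its image is an affine subspace that contains $0$, because $\Sol\ne\emptyset$. Choose a basis $b_1,\dots,b_m$ of the image, and write
\[
s(z^i(u))=\sum_\nu a_\nu(u)\,b_\nu .
\]
Each $a_\nu$ is a linear combination of the functions $s_e(z^i_c,z^i_{c'})$.

Extend $s_e$ arbitrarily to $N_c\times N_{c'}$. It vanishes on $H_e$, so $s_e(y_c,y_{c'})\in\cI_r$. By~(R1), $s_e(z^i_c,z^i_{c'})\in\cI_{2t_i}$. Hence $a_\nu\in\cI_{2t_i}$, and $a_\nu\equiv_{2(p-1)t_i}0$ by~(R2).

Fix $q\in\Sol$. For $a\in\F_p$ choose $q_{\nu,a}\in\Sol^i$ with $s(q_{\nu,a})=ab_\nu$, taking $q_{\nu,0}=q$. Define
\[
v_0=z^i(u),\qquad v_\nu=d(v_{\nu-1},\,q_{\nu,a_\nu(u)},\,q),\qquad z^{i+1}(u)=v_m .
\]
Then $v_m\in\Sol^i$ and $s(v_m)=s(z^i(u))-\sum_\nu a_\nu(u)b_\nu=0$. So $z^{i+1}$ takes values in $\Sol^{i+1}$.

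The coordinate $z^{i+1}_c$ is a term of $N_c$ applied to $z^i_c$, to a constant, and to one function of each $a_\nu$. If all $a_\nu$ are replaced by $0$, this term returns $z^i_c$, since $d(x,q,q)=x$. By Lemma~\ref{lem:degree}, any function of the term is a sum of functions of at most $D$ of its arguments. Applying~(R1) to each summand gives $z^{i+1}_c\equiv_{t_{i+1}}z^i_c$. Finally, take $z=z^h$ and $t=t_h$.
\end{proof}

\subsection{Affine Quotients}\label{sec:affine}
We now fix $\ell\geq r$ to be at least the bound of Lemma~\ref{lem:rounding} for all $p\in P_0$, where $n_0$ is the number of orbits of $r$-tuples.

Suppose that $M$ has a $p$-affine quotient. By Theorem~\ref{thm:zhuk}(iv), we may compose the quotient map with a coordinate projection. This gives a surjective homomorphism $\varphi\colon M\to\Z_p$, where $g$ acts on $\Z_p$ as a multiple of the sum of its arguments. Idempotence shows that $p$ does not divide the arity of $g$. Since $p\le k$, condition~(b) gives $p\in P_0$. Moreover, some term acts on $\Z_p$ as $x-y+z$.

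Put $C=\{(x,w)\in A'\mid M_x=M\}$. For every unary polynomial $f$ of $\Sigma$ there are $a\in\Z_p$ and constants $b_c$ such that
\[
\varphi(f(\sigma)_c)=a\,\varphi(\sigma_c)+b_c\qquad\text{for all $\sigma\in\Sigma$ and $c\in C$.}
\]
The \emph{slope} $a$ depends only on the underlying term, so it is the same for all $c$. Among the polynomials of non-zero slope, choose one with an image of least size, and let $\varepsilon$ be an idempotent power of it. Then $\varepsilon$ has slope $1$, and idempotence forces $b_c=0$. Put $N=\varepsilon(\Sigma)$, with those polynomials of $\Sigma$ that preserve $N$ as its operations.

\begin{lemma}\label{lem:minimal}
$N$ has a Mal'tsev polynomial $d$, and $(N;d)$ is $p$-triangular.
\end{lemma}
\begin{proof}
If $f$ preserves $N$ and has non-zero slope, then $f\varepsilon$ has non-zero slope and image $f(N)$. By minimality, $f$ permutes $N$.

Let $m$ be a term that acts on $\Z_p$ as $x-y+z$, fix $a\in N$, and put $x\cdot y=\varepsilon(m(x,a,y))$. Fixing either argument gives a polynomial of slope $1$, so this is a quasigroup operation on $N$. By finiteness, its two divisions are polynomials too. Hence $d(x,y,z)=(x/(y\backslash y))\cdot(y\backslash z)$ is a Mal'tsev polynomial.

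For $c\in C$, the map $\sigma\mapsto\varphi(\sigma_c)$ sends $N$ onto $\Z_p$. All operations of $N$ induce affine maps there, so $d$ induces $x-y+z$. This quotient is polynomially equivalent to $(\Z_p;+)$.

Let $e$ be an idempotent unary polynomial of $N$. If its slope is non-zero, it is a permutation and hence the identity. If its slope is zero, then $x\mapsto d(x,e(x),a)$ has slope $1$ and is a permutation. This permutation is constant on $e(N)$, so $e$ is constant. Thus $N$ is E-minimal, and Theorem~\ref{thm:hm} applies.
\end{proof}

Polynomials of $\Sigma$ act coordinatewise. So $\varepsilon$ induces maps $\varepsilon_Y$ on $\Sigma_Y$, and $d$ induces operations on $N_Y=\varepsilon_Y(\Sigma_Y)$, and both commute with restrictions. Each $(N_Y;d)$ is a homomorphic image of $(N;d)$. It is therefore $p$-triangular, and it has at most $n_0$ elements.

We apply Lemma~\ref{lem:rounding} to the algebras $N_Y$, with the graphs of the restrictions $N_Y\to N_{Y'}$, for $Y'\subseteq Y$, as constraints. Then $\Sol$ is the set of compatible families in $\prod_YN_Y$. It contains $N$, so it is non-empty.

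For $u\in\Omega$ with $u|_{\overline Y}\in L_{\overline Y}$, let $y_Y(u)$ be the image under $\varepsilon_Y$ of the orbit of $(u|_{\overline Y})^Y$. This is defined by Lemma~\ref{lem:product}(i). For all other $u$, let $y_Y(u)$ be a fixed element of $N_Y$. The hypothesis of Lemma~\ref{lem:rounding} holds for the constraint given by $Y'\subseteq Y$, with $U=\overline Y$. We obtain $z\colon\Omega\to\Sol$ with $z_Y\equiv_\ell y_Y$ for all $Y$.

Let $E$ be a $p$-design of $L$. For $x$ with $M_x=M$, let $\kappa_x$ be the value of $E$ on the function $u\mapsto\varphi(\pi(u(x)))$. Since $\varepsilon$ preserves the values of $\varphi$,
\[
E(\varphi\circ z_{(x,w)})=E(\varphi\circ y_{(x,w)})=\kappa_x\qquad\text{for every $(x,w)\in C$.}
\]
The set $W=\{(\varphi(o_c))_{c\in C}\mid o\in\Sol\}$ is closed under $x-y+z$, so it is an affine subspace of $\F_p^C$. An affine equation that holds on $W$ holds identically for the functions $\varphi\circ z_c$. Applying $E$, we see that it holds for $(\kappa_x)_{(x,w)\in C}$. So this vector lies in $W$.

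We have found a compatible family whose colour at each $(x,w)\in C$ lies in the proper subuniverse $\varphi^{-1}(\kappa_x)$ of $M$. Lemma~\ref{lem:product}(iii) completes the proof of Lemma~\ref{lem:step}.

\begin{proposition}\label{prop:colours}
If $\A$ has a $(2^k+1)$-consistent system, then it has a $1$-consistent system in which the values of each variable all have the same colour.
\end{proposition}
\begin{proof}
Order the subsets of $[k]$ linearly so that smaller sets come first. Apply Lemma~\ref{lem:step} to the last set $M$ that occurs as some $M_x(L)$. In the new system, only earlier sets occur. After at most $2^k$ steps, all $M_x$ are singletons. A $(j+1)$-consistent system is also $j$-consistent, so the result is $1$-consistent.
\end{proof}

For finite $\B$, such a system consists of the restrictions of a solution. So the algorithm is already shown to be correct in that case.

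\section{Solutions from Determined Colours}\label{sec:temporal}
Now let $\B$ be finite-on-top-of-temporal. We prove the following.

\begin{lemma}\label{lem:determined}
If $\A$ has a $1$-consistent system in which each variable $x$ takes only values of one colour $c(x)$, then $\A$ has a solution.
\end{lemma}

\subsection{Normal Forms for Algebraic Products}
Let $\Pf$ be a first-order expansion of $(\Q^n;<_1,\dots,<_n,=_1,\dots,=_n)$, where $n\ge2$ and the index indicates the coordinate that is compared. Polymorphisms of $\Pf$ act coordinatewise. Their $i$-th components form a locally closed clone $\mathcal D_i$~\cite[Proposition~3.5]{Products}.

\begin{theorem}[{\cite[Proposition~4.38]{Products}}]\label{thm:normal}
Let $J\subseteq[n]$. Suppose that $\mathcal D_i$ contains $\tll$ for $i\in J$, and contains $\ppop$ but not $\lex$ for $i\notin J$. Then every relation of $\Pf$ is defined by a conjunction of clauses $\chi\vee\psi$. Here $\chi$ is a disjunction of disequalities in coordinates from $J$, and $\psi$ is either a quantifier-free formula about a single coordinate $i\notin J$, or has the form
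\[
z_1<_iz_0\vee\dots\vee z_m<_iz_0\vee(z_0=_i\dots=_iz_m)
\]
with $i\in J$, where the last disjunct may be absent.
\end{theorem}

\subsection{Free Sets}
The coordinates outside $J$ are handled by the greedy method of~\cite{BK}, with the free sets read off from a certificate.

\begin{lemma}\label{lem:free}
Let $t$ be $\min$ or $\mi$, or let $t=\mx$ and $2\in P_0$. Consider an instance whose relations have arity at most $r$, are first-order definable in $(\Q;<)$, and are preserved by $t$. If it has a $1$-consistent system $L$, then it has a solution.
\end{lemma}
\begin{proof}
For a constraint with relation $H\subseteq\Q^U$, let $\mathcal M(H)$ consist of $\emptyset$ and the sets on which some tuple of $H$ attains its minimum. Shift two tuples so that they have the same minimum, and apply $t$. This shows that $\mathcal M(H)$ is closed under union for $\min$, under intersection for $\mi$, and under symmetric difference for $\mx$.

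Let $e$ be the least value in $L$, say $e\in L_{x_0}$, and let $K$ be a certificate with $K_{x_0}=\{e\}$. For every $u\in K_U$, the set $u^{-1}(e)$ belongs to $\mathcal M(H)$. We define a set $F$ of variables that contains $x_0$.
\begin{itemize}
\item For $\min$, let $F=\{x\mid e\in K_x\}$. Then $F\cap U$ is the union of the sets $u^{-1}(e)$.
\item For $\mi$, let $F=\{x\mid K_x=\{e\}\}$. Then $F\cap U$ is their intersection.
\item For $\mx$, take a $2$-design $E$ of $K$. Put $x$ into $F$ if $E$ has value $1$ on the indicator function of ``$x$ has value $e$''. Then $F\cap U$ is the symmetric difference of the sets $u^{-1}(e)$ over those $u\in K_U$ on whose indicator function $E$ has value $1$.
\end{itemize}
In all cases, $F\cap U\in\mathcal M(H)$ for every constraint.

Project all constraints to the variables outside $F$. The projected relations are preserved by $t$, and the restricted system is $1$-consistent. By induction on the number of variables, there is a solution $s$. Extend $s$ by giving all of $F$ one value below the values of $s$.

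Consider a constraint that meets $F$. Take $u\in H$ whose minimum is $0$ and is attained exactly on $F\cap U$, and take $u'\in H$ that agrees with $s$ outside $F$. By Theorem~\ref{thm:temporal}(ii), $\ppop(u,u')\in H$. This tuple has the same order type as our assignment, so the constraint holds.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:determined}}
By condition~(a), each $\mathcal C_i$ contains some $t_i\in\mathcal T_P$. After reversing the order on some colours, we may assume that $t_i\in\{\min,\mi,\mx,\tll\}$.

Put $n=k+1$; the extra coordinate only ensures $n\ge2$. Replace each constraint $\phi(x_1,\dots,x_s)$ by the relation $H_\phi$ of those $(z_1,\dots,z_s)\in(\Q^n)^s$ for which the elements $(c(x_j),z_j[c(x_j)])$ satisfy $\phi$. Let $\Pf$ be the expansion by these relations. Every polymorphism of $\B$ induces one of $\Pf$, so $t_i\in\mathcal C_i\subseteq\mathcal D_i$ for $i\le k$. Also $t_n:=\tll\in\mathcal D_n$.

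Let $J=\{i\mid\lex\in\mathcal D_i\}$. By Theorem~\ref{thm:temporal}(ii), the hypothesis of Theorem~\ref{thm:normal} holds, and $t_i\ne\tll$ for $i\notin J$.

Map $(i,a)$ to the vector with $a$ in coordinate $i$ and $0$ elsewhere. The image $L$ of the given system is a $1$-consistent system for the new instance. It suffices to solve this instance, since we can then read off coordinate $c(x)$ of each variable $x$. We construct the solution one coordinate at a time.

\emph{Coordinates $i\in J$.} Enumerate one certificate $K$ for each $U$ and $u\in L_U$. Let $m_K(x)$ be the least $i$-th coordinate of a value in $K_x$. Order the variables in coordinate $i$ by comparing the vectors $(m_K(x))_K$ lexicographically.

\emph{Coordinates $i\notin J$.} For a constraint $\phi$ with variable set $U$, intersect $H_\phi$ with all equalities in coordinates from $J$ that hold throughout $L_U$, and project to coordinate $i$. The resulting relation $H_{\phi,i}$ is preserved by $\mathcal D_i$, and it contains the projection of $L_U$. By Lemmas~\ref{lem:closure} and~\ref{lem:free}, the constraints $H_{\phi,i}$ have a common solution, which we use in coordinate $i$.

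Consider a clause $\chi\vee\psi$ of $H_\phi$. If some $u\in L_U$ satisfies $\chi$, then the certificate of $u$ separates the two variables in question, and our assignment satisfies $\chi$. So assume that $\chi$ fails throughout $L_U$. If $\psi$ concerns a coordinate $i\notin J$, then it holds on all of $H_{\phi,i}$, and we are done.

Otherwise, $\psi$ has the displayed form with $i\in J$, and it holds throughout $L_U$. For a certificate $K$, take $u\in K_U$ that attains $m_K(z_0)$. If $u$ satisfies a strict inequality of $\psi$, then so does $m_K$. If not, then the last disjunct is present and holds for $u$, so $m_K(z_j)\le m_K(z_0)$ for all $j$. In both cases $m_K$ satisfies $\psi$. The first $K$ for which the values $m_K(z_j)$ are not all equal now yields a strict inequality of $\psi$ in the lexicographic order. If there is no such $K$, the last disjunct is present and holds.\qed

\medskip
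Together with Proposition~\ref{prop:colours}, this gives the following.

\begin{proposition}[Correctness]\label{prop:correct}
Under the conditions of Theorem~\ref{thm:algebraic}, the algorithm of Section~\ref{sec:algorithm} accepts exactly the instances that have a solution.
\end{proposition}

\section{Implementation in Rank Logic}\label{sec:implementation}
\begin{proposition}\label{prop:upper}
Under the conditions of Theorem~\ref{thm:algebraic}, $\CSP(\B)$ is definable in $\FPR_{P_0}$.
\end{proposition}
\begin{proof}
Code a value of the sample by its colour and its position, using two number variables. Each relation of $\B$ is a union of orbits, so on the sample it is defined by comparing codes. A family of lists is then a relation on $r$-tuples of variable--value pairs, with repetitions allowed. The initial family, which contains all maps that satisfy the constraints on their domain, is definable.

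First consider designs. For a map $u$ on at most $\ell$ variables with $u(x)\in L_x$ throughout, let $e_u\in\cF_\ell$ be its indicator function. These functions span $\cF_\ell$ and satisfy
\begin{equation}\label{eq:marginal}
e_u=\sum_{a\in L_x}e_{u\cup\{x\mapsto a\}}
\end{equation}
whenever $u$ has fewer than $\ell$ variables and $x$ is not among them. Fix one value in each $L_x$. Using~\eqref{eq:marginal}, every $e_u$ can be rewritten in terms of those that avoid the fixed values, and the latter are linearly independent. So~\eqref{eq:marginal} generates all linear relations.

A $p$-design is therefore the same as a solution of the linear system with unknowns $E(e_u)$ that consists of the equations~\eqref{eq:marginal}, the equation $E(1)=1$, and the equations $E(e_u)=0$ for invalid $u$. Index the unknowns by tuples of variable--value pairs, and equate tuples that describe the same map. The system is definable from $L$, and rank operators over $\F_p$ test its solvability.

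For a family of lists $L$, let $\Max_j(L)$ be the greatest $j$-consistent system contained in $L$, or the empty family if there is none. It is well defined, because unions of $j$-consistent systems are $j$-consistent.

To obtain $\Max_0(L)$, repeatedly delete the maps that lack a restriction or an extension in the current family. Then test that all lists are non-empty and that there is a $p$-design for each $p\in P_0$.

To obtain $\Max_{j+1}(L)$, repeat the following until nothing changes. Apply $\Max_0$. Then delete, in parallel, every $u\in L_U$ for which $\Max_j$ returns the empty family when $L_U$ is replaced by $\{u\}$. Every $(j+1)$-consistent subsystem survives these steps, and a non-empty final family is $(j+1)$-consistent.

Each loop is an inflationary fixed point on the set of deleted maps, and $(U,u)$ is a bounded tuple of parameters for the inner loops. The nesting depth depends only on $k$. Proposition~\ref{prop:correct} finishes the proof.
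\end{proof}

\section{Obstructions and the Classification}\label{sec:obstructions}
Gr\"adel and Pakusa~\cite{GP} proved that $\CSP(\Zs_p)$ is not definable in $\FPR_P$ for $p\notin P$; see also~\cite{LP}. Their proof uses the automorphisms of the instances, which come from solutions of a homogeneous linear system. For $\X$ we need systems with trivial kernel, like those behind the multipedes of~\cite{GS}, which were used for $\FPC$ in~\cite{BR}. We replace automorphisms by local shifts and pass to the Fourier basis, as in the polynomial calculus lower bounds of~\cite{BGIP}.

\begin{lemma}\label{lem:random}
For every $w$ there is a system of equations $\lambda_e\cdot x=b_e$ over $\F_2$, with three variables in each, such that
\begin{enumerate}[(i)]
\item the system has no solution, and its homogeneous version has only the zero solution;
\item the sum of any $j\le4w$ of the vectors $\lambda_e$ has weight at least $j/2$.
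\end{enumerate}
\end{lemma}
\begin{proof}
For large $n$, choose $m=\lfloor n^{1.1}\rfloor$ independent random triples from $n$ variables.

For fixed $j$ and $s<1.9j$, the expected number of $j$-sets of triples that cover only $s$ variables is $O(m^jn^{s-3j})=o(1)$. So with high probability any $j\le4w$ triples cover at least $1.9j$ variables. At least $2\cdot1.9j-3j\ge j/2$ of these occur exactly once, which gives~(ii).

A vector of weight $s\geq 1$ has odd intersection with a random triple with probability at least $s/(10n)$. To see this, count triples that meet it once if $s\le n/2$, and three times otherwise. So the expected number of non-zero homogeneous solutions is at most $\sum_{s\ge1}n^se^{-sm/(10n)}=o(1)$. Since $m>n$, some right-hand side has no solution.
\end{proof}

\begin{proposition}\label{prop:X}
If $2\notin P$, then $\CSP(\X)$ is not definable in $\FPR_P$.
\end{proposition}
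\begin{proof}
Let $X_4(x,y,z,t)$ be defined by $\exists h\,(X(x,y,h)\wedge X(h,z,t))$. It suffices to show that $\CSP(\Q;X,X_4)$ is not definable. Suppose that a sentence $\Psi$ defines it. Counting terms, and hence quantifiers over elements, can be expressed as ranks of diagonal matrices over $\F_3$. So we may assume that element variables are bound only by fixed points and by rank operators in odd characteristic, and that no variable is bound twice. Let $s\geq1$ bound the number of element variables in $\Psi$. Put $w=4s$, and take a system from Lemma~\ref{lem:random} with variable set $V$.

\emph{The instances.} The instance $\A_b$ has domain $(V\times\F_2)\cup\{t\}$. It contains the constraints $X((v,a),(v,a+1),t)$ for all $v$ and $a$. For each equation $v_1+v_2+v_3=b_e$, it contains
\[
X_4((v_1,a_1),(v_2,a_2),(v_3,a_3),t)\qquad\text{whenever }a_1+a_2+a_3=1+b_e .
\]
The instance $\A_0$ is defined in the same way with all right-hand sides $0$.

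Give $t$ and all $(v,1)$ the value $0$, and all $(v,0)$ the value $1$. This solves $\A_0$: for $X_4$, take $h=0$ if the first two values differ, and $h=2$ if they agree.

Suppose that $\A_b$ has a solution, and let $\zeta$ indicate the elements of least value. The witnesses $h$ have at least that value, and each $X$-triple contains it an even number of times. With $x_v=\zeta(v,0)$ and $\tau=\zeta(t)$, we get $\zeta(v,a)=x_v+a\tau$ and $\lambda_e\cdot x=b_e\tau$ for all $e$. By Lemma~\ref{lem:random}(i), first $\tau=0$ and then $x=0$. This contradicts $\zeta\ne0$.

\emph{Good shifts.} For $S\subseteq V$ with $|S|\le w$, consider the sets of at most $2w$ equations whose left-hand sides sum to a vector supported in $S$. By Lemma~\ref{lem:random}(ii), they are closed under symmetric difference, and different sets have different sums. So the sums form a subspace $W_S$, and adding up right-hand sides defines a linear map on $W_S$. Call $\delta\in\F_2^S$ \emph{good} if $\lambda\mapsto\lambda\cdot\delta$ agrees with this map on $W_S$.

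For $S\subseteq S'$ of size at most $w$ we have $W_S=W_{S'}\cap\F_2^S$. Hence good shifts restrict to good shifts, and every good shift on $S$ extends to a good shift on $S'$. A shift acts by $(v,a)\mapsto(v,a+\delta_v)$ and fixes $t$.

We claim that every subformula or term of $\Psi$ has the same value at $\bar c$ in $\A_0$ as at $\bar c+\delta$ in $\A_b$, for all good $\delta$ defined on the variables of $V$ that occur in $\bar c$, and for all values of the number variables. The proof is by induction on the formula and on the stages of fixed points, whose parameters are included in $\bar c$. Atomic formulas have this property by construction. The only other step that needs an argument is a rank term.

\emph{Rank terms.} Let the parameters be $\bar c$ and $\bar c+\delta_0$, with $\delta_0$ good on the set $S_0$ of variables in $\bar c$. Let $G_0$ and $G_b$ be the two matrices over $\F_q$, where $q$ is odd. Group the rows into blocks by forgetting the $\F_2$-components of their index tuples, and likewise the columns. In each block, apply the Fourier transform with the characters $\bar a\mapsto(-1)^{\chi\cdot\bar a}$. This is invertible over $\F_q$, so the resulting matrices $\widehat G_0$ and $\widehat G_b$ have the same ranks as $G_0$ and $G_b$.

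To a new row or column, attach the vector $\lambda\in\F_2^V$ obtained by adding the variables at the positions selected by $\chi$. It has weight at most $s$. Consider an entry with attached vectors $\lambda$ and $\lambda'$. By the induction hypothesis, it satisfies
\begin{equation}\label{eq:fourier}
\widehat G_b=(-1)^{(\lambda+\lambda')\cdot\delta}\,\widehat G_0
\end{equation}
for every good extension $\delta$ of $\delta_0$ to the variables of the two blocks.

Write $\lambda\approx\lambda'$ if $(\lambda+\lambda')\cdot\delta$ has the same value $\gamma(\lambda,\lambda')$ for all good extensions $\delta$ of $\delta_0$ to the two supports. By the extension property, we may equally use any larger domain of size at most $w$. Any three supports fit into such a domain together with $S_0$. So $\approx$ is an equivalence relation, and $\gamma(\lambda,\lambda'')=\gamma(\lambda,\lambda')+\gamma(\lambda',\lambda'')$ within each class. Choosing a representative in each class, we obtain a function $\eta$ with $\gamma(\lambda,\lambda')=\eta(\lambda)+\eta(\lambda')$.

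If $\lambda\not\approx\lambda'$, then~\eqref{eq:fourier} holds with both signs, so the entry is zero in both matrices. Therefore $\widehat G_b$ arises from $\widehat G_0$ by multiplying each row and each column by its sign $(-1)^{\eta(\lambda)}$. The ranks agree, which proves the claim.

For the empty tuple, the claim says that $\Psi$ does not distinguish $\A_0$ from $\A_b$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:algebraic}]
Conditions (a) and (b) imply item~1 by Proposition~\ref{prop:upper}.

Assume item~1. By~\cite{GP} and Proposition~\ref{prop:X}, $\B$ does not pp-construct $\Zs_p$ for $p\notin P$, nor $\X$ if $2\notin P$. The defining sentence uses only finitely many primes, and $K_3$ pp-constructs every $\Zs_p$. So $\B$ does not pp-construct $K_3$ either. This is item~2.

Assume item~2. Suppose that (a) fails for some $i$; we argue as in~\cite{BG}. The clone $\mathcal C_i$ is locally closed and contains $\Aut(\Q;<)$. So for each $t\in\mathcal T_P$ there is a relation that is preserved by $\mathcal C_i$ but not by $t$. These finitely many relations are pp-definable in $\B$ on $C_i$. Together with $<$, they form a structure that contradicts item~2 by Theorem~\ref{thm:temporal}(i).

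For (b), let $n$ be the product of the primes $p\le k$ outside $P$ and of one prime larger than $k+1$. Suppose that no $\widetilde f$ is an $n$-ary WNU. Apply Theorem~\ref{thm:zhuk}(v) to the algebra of all $\widetilde f$ on $[k]$. Invariant relations of a quotient of a subalgebra pull back to pp-definable relations of $\B$. If the quotient is essentially unary, all its operations are projections, and $\B$ pp-constructs $K_3$. If it is $p$-affine with $p\mid n$, then $p\le k$ and so $p\notin P$. In that case $\B$ pp-constructs $\Z_p^s$ with $x+y=z+t$ and all singletons, and hence $\Zs_p$. Both outcomes contradict item~2.
\end{proof}

Corollary~\ref{cor:dichotomy} follows by taking all primes. Indeed, $\FPR$ can be evaluated in polynomial time, all our CSPs are in NP, and a pp-construction of $K_3$ gives NP-hardness.

\section{Bounded Colour Class Size}\label{sec:capture}
We use the usual greedy approach to canonisation, as in~\cite{AGGP}, and the connection between isomorphism and coset constraints, as in~\cite{BerkholzGrohe}.

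\begin{proof}[Proof of Theorem~\ref{thm:capture}]
Let $s\ge2$ bound the arities. Let $\mathfrak G$ be the structure on $\Sym(c)$ with all relations of arity at most $s$ that are closed under $xy^{-1}z$. It has a Mal'tsev polymorphism, so it does not pp-construct $K_3$. By Corollary~\ref{cor:dichotomy}, $\CSP(\mathfrak G)$ is in $\FPR$.

Let $V_1,\dots,V_n$ be the classes of the preorder of the input, in order. A \emph{labelling} of $V_i$ is a bijection onto $[|V_i|]$. Labellings of all classes produce a copy of the input on $\bigcup_i\{i\}\times[|V_i|]$. For $I\subseteq[n]$ with $|I|\le s$, the \emph{$I$-part} of the copy is its substructure on the classes in $I$. There are boundedly many candidates for it, and they are linearly ordered by their descriptions.

Go through the sets $I$ in lexicographic order. For each, prescribe the least candidate that some labelling of the classes realises together with all earlier prescriptions. At the end, the prescriptions describe an ordered copy of the input that depends only on its isomorphism type.

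Whether given prescriptions can be realised is an instance of $\CSP(\mathfrak G)$. Its variables are all labellings $o$ of single classes, each coded by a $c$-tuple of elements. The value $g_o$ means that $g_o\circ o$ is the chosen labelling. The constraints are the following.
\begin{itemize}
\item For a labelling $o$ of $V_i$, the value $g_o$ lies in the subgroup $\Sym(|V_i|)$.
\item For labellings $o,o'$ of the same class, $g_o\circ o=g_{o'}\circ o'$.
\item For a prescribed $I$ and labellings $o_i$ of $V_i$, $i\in I$, the maps $g_{o_i}\circ o_i$ realise the prescribed $I$-part.
\end{itemize}
All these relations are closed under $xy^{-1}z$, and the instance is definable from the input and the current prescriptions. The greedy loop is a fixed point on the number sort. So the canonical copy is definable in $\FPR$. By the Immerman--Vardi theorem (see~\cite{Libkin}), every polynomial-time property of this ordered copy is definable too.
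\end{proof}

\section{Conclusion and Open Problems}\label{sec:conclusion}
For finite and finite-on-top-of-temporal templates, linear algebra over prime fields is all that has to be added to $\FPC$ to reach the tractable CSPs. The template determines which fields are required. The Bodirsky--Pinsker dichotomy conjecture for reducts of finitely bounded homogeneous structures (see~\cite{Book}) is not settled by our methods, since Section~\ref{sec:colours} needs a finite quotient on which all polymorphisms act. We close with two questions.
\begin{itemize}
\item Let $\B$ be a reduct of a finitely bounded homogeneous structure that does not pp-construct $K_3$. Is $\CSP(\B)$ definable in $\FPR$? The structures with a first-order interpretation in $(\Q;<)$ are a natural next case.
\item Our nesting depth is exponential in the number of colours. Does a depth that is independent of the template suffice if the degree of the designs may grow?
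\end{itemize}

\begin{thebibliography}{99}
\bibitem{AGGP} F. Abu Zaid, E. Gr\"adel, M. Grohe, and W. Pakusa. Choiceless polynomial time on structures with small Abelian colour classes. In \emph{MFCS}, 2014.
\bibitem{ABD} A. Atserias, A. Bulatov, and A. Dawar. Affine systems of equations and counting infinitary logic. \emph{Theoret. Comput. Sci.} 410, 2009.
\bibitem{BHZ} L. Barto, M. Hadek, and D. Zhuk. Toward a uniform algorithm and uniform reduction for constraint problems. arXiv:2604.06335, 2026.
\bibitem{BartoKozik} L. Barto and M. Kozik. Constraint satisfaction problems solvable by local consistency methods. \emph{J. ACM} 61, 2014.
\bibitem{BOP} L. Barto, J. Opr\v sal, and M. Pinsker. The wonderland of reflections. \emph{Israel J. Math.} 223, 2018.
\bibitem{BerkholzGrohe} C. Berkholz and M. Grohe. Linear Diophantine equations, group CSPs, and graph isomorphism. In \emph{SODA}, 2017.
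\bibitem{BermanBlok} J. Berman and W. J. Blok. Free spectra of nilpotent varieties. \emph{Algebra Universalis} 24, 1987.
\bibitem{Book} M. Bodirsky. \emph{Complexity of Infinite-Domain Constraint Satisfaction}. Cambridge University Press, 2021.
\bibitem{BG} M. Bodirsky and P. A. Grzywaczyk. Finite-on-top-of-temporal CSPs in fixed-point logic. arXiv:2610.18287, 2026.
\bibitem{Products} M. Bodirsky, P. Jonsson, B. Martin, A. Mottet, and \v Z. Semani\v sinov\'a. Complexity classification transfer for CSPs via algebraic products. \emph{SIAM J. Comput.} 53, 2024.
\bibitem{BK} M. Bodirsky and J. K\'ara. The complexity of temporal constraint satisfaction problems. \emph{J. ACM} 57, 2010.
\bibitem{BMT} M. Bodirsky, H. D. Macpherson, and J. Thapper. Constraint satisfaction tractability from semi-lattice operations on infinite sets. \emph{ACM Trans. Comput. Log.} 14, 2013.
\bibitem{BPT} M. Bodirsky, M. Pinsker, and T. Tsankov. Decidability of definability. \emph{J. Symb. Log.} 78, 2013.
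\bibitem{BR} M. Bodirsky and J. Rydval. On the descriptive complexity of temporal constraint satisfaction problems. \emph{J. ACM} 70, 2023.
\bibitem{Bulatov} A. Bulatov. A dichotomy theorem for nonuniform CSPs. In \emph{FOCS}, 2017.
\bibitem{BGIP} S. Buss, D. Grigoriev, R. Impagliazzo, and T. Pitassi. Linear gaps between degrees for the polynomial calculus modulo distinct primes. \emph{J. Comput. System Sci.} 62, 2001.
\bibitem{DGHKP} A. Dawar, E. Gr\"adel, B. Holm, E. Kopczy\'nski, and W. Pakusa. Definability of linear equation systems over groups and rings. \emph{Log. Methods Comput. Sci.} 9, 2013.
\bibitem{DGHL} A. Dawar, M. Grohe, B. Holm, and B. Laubner. Logics with rank operators. In \emph{LICS}, 2009.
\bibitem{FM} R. Freese and R. McKenzie. \emph{Commutator Theory for Congruence Modular Varieties}. Cambridge University Press, 1987.
\bibitem{GP} E. Gr\"adel and W. Pakusa. Rank logic is dead, long live rank logic! \emph{J. Symb. Log.} 84, 2019. arXiv:1503.05423.
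\bibitem{GS} Y. Gurevich and S. Shelah. On finite rigid structures. \emph{J. Symb. Log.} 61, 1996.
\bibitem{HM} D. Hobby and R. McKenzie. \emph{The Structure of Finite Algebras}. American Mathematical Society, 1988.
\bibitem{Libkin} L. Libkin. \emph{Elements of Finite Model Theory}. Springer, 2004.
\bibitem{Lichter} M. Lichter. Separating rank logic from polynomial time. \emph{J. ACM} 70, 2023.
\bibitem{LP} M. Lichter and B. Pago. Limitations of affine integer relaxations for solving constraint satisfaction problems. arXiv:2407.09097, 2024.
\bibitem{Mottet} A. Mottet. Algebraic and algorithmic synergies between promise and infinite-domain CSPs. arXiv:2501.13740, 2025.
\bibitem{OC} A. \'O Conghaile. Cohomology in constraint satisfaction and structure isomorphism. In \emph{MFCS}, 2022.
\bibitem{Zhuk} D. Zhuk. A proof of the CSP dichotomy conjecture. \emph{J. ACM} 67, 2020.
\bibitem{ZhukStrong} D. Zhuk. Strong subalgebras and the constraint satisfaction problem. \emph{J. Mult.-Valued Logic Soft Comput.} 36, 2021. arXiv:2005.00593.
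\bibitem{ZhukSingleton} D. Zhuk. Singleton algorithms for the constraint satisfaction problem. arXiv:2509.18434, 2025.
\end{thebibliography}
\end{document}
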